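\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Acc}{\mathrm{Acc}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\spn}{\mathrm{sp}}
\newcommand{\slex}{\mathsf{slex}}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Compressed first-order problems in hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every first-order definable relation on a torsion-free hyperbolic group can be decided in polynomial time, even when the group elements are given by straight-line programs.
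\end{abstract}

\section{Introduction}

Holt, Lohrey and Schleimer \cite{HLS} showed that the word and conjugacy problems of a hyperbolic group can be solved in polynomial time when the input words are given by straight-line programs (SLPs). Holt and Rees \cite{HR} extended the result on the word problem to groups hyperbolic relative to free abelian subgroups. Each of these problems asks whether one particular first-order formula holds of the input. In this article we treat all formulas at once, for torsion-free hyperbolic groups.

\begin{theoremA}\label{thm:main}
Let $G$ be a torsion-free hyperbolic group, and let $\varphi$ be a first-order formula in the language of groups, with $k$ free variables and with constants from $G$ allowed. There is a deterministic polynomial time algorithm that, given SLPs for $p_1,\ldots,p_k\in G$, decides whether $\varphi(p_1,\ldots,p_k)$ holds in $G$.
\end{theoremA}

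There is no restriction on the alternation of quantifiers. The simplest special cases decide whether a compressed word represents a commutator, a product of ten squares, or a value of any other fixed group word. For problems of that kind we also find a solution.

\begin{theoremA}\label{thm:eq}
Let $G$ be as above, and fix a finite system of equations $U(x,p)=1$. Given SLPs for a tuple $p$, we can decide in polynomial time whether the system has a solution $x$ in $G$ and, if it does, compute SLPs for one.
\end{theoremA}

A system with compressed coefficients can be rewritten as an ordinary system of polynomial size, so the work of Ciobanu and Elder \cite{CE} gives a polynomial space bound for existential formulas. Quadratic equations with uncompressed coefficients were treated by Grigorchuk and Lysionok \cite{GrL}, and the compression of solutions is studied in \cite{DKM}. The recent preprint \cite{EB} uses shortening and formal solutions to bound the lengths of witnesses for certain formulas. Length bounds do not suffice here, since the input words may already be exponentially long.

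Our proof has three parts. First we run the shortening argument of Rips and Sela \cite{RS1} in a Cayley graph in which all subwords of the input have been added as generators. This reduces the problem to solutions that are products of boundedly many such subwords. For solvability in free groups, a reduction of this kind is provided by the cut equations of Kharlampovich and Myasnikov \cite{KM1}. To handle a second quantifier we need a version with parameters of the theorems on formal solutions in \cite{Se2,KM1}, and we prove it by Sela's method of test sequences.

There can still be exponentially many of these solutions. In the second part we describe them by automata of polynomial size, using Je\.z's recompression \cite{Je,DJP} and the canonical representatives of \cite{RS2}. In the third part we show that a Diophantine condition holds for every tuple accepted by an automaton as soon as it holds for polynomially many explicit ones. This is in the spirit of Plandowski's test sets \cite{Pl}, and we deduce it from a chain condition that Sela \cite{Se8} established in his proof of stability.

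Theorem~\ref{thm:main} depends on two deep results, that chain condition and a form of quantifier elimination, which we quote as Propositions~\ref{prop:qe} and~\ref{prop:chain}. Theorem~\ref{thm:eq} uses neither. We do not treat groups with torsion, or the relatively hyperbolic groups of \cite{HR}. The algorithm and the degree of its running time depend on $G$ and $\varphi$, and we make no claim that they can be computed from $\varphi$.

Section~\ref{sec:defs} fixes notation, and Section~\ref{sec:background} states the results that we quote. Test sets are the subject of Section~\ref{sec:test}. The automata are constructed for free groups in Section~\ref{sec:free} and for hyperbolic groups in Section~\ref{sec:hyp}. Section~\ref{sec:geom} contains the shortening argument and the proof of Theorem~\ref{thm:eq}. Section~\ref{sec:inv} deals with formal solutions, and Section~\ref{sec:final} completes the proof of Theorem~\ref{thm:main}.

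\section{Definitions and notation}\label{sec:defs}

For cyclic $G$ both theorems reduce to linear equations and congruences over $\Z$. So from now on $G$ is a non-cyclic torsion-free hyperbolic group.

\subsection{Words and straight-line programs}
We fix a finite ordered inverse-closed generating set $\Sigma$ of $G$, with Cayley graph $\Gamma$ and word length $|\cdot|$. We write $F$ for the free group whose letters and inverse letters are the elements of $\Sigma$, and $\slex(g)$ for the shortlex least word representing $g\in G$.

An SLP is a context-free grammar that derives exactly one word. In all algorithms, words and group elements are specified by SLPs. Products, inverses, powers with binary exponents, lengths, subwords and free reductions are computable in polynomial time \cite{Lo}, and so is $\slex(g)$ \cite{HLS}.

\subsection{Automata}
An \emph{automaton} $\cA$ over a group is a finite directed graph with an initial and a final state, whose edges are labelled by group elements. The label of a path is the product of the labels of its edges. The set $\Acc(\cA)$ of \emph{accepted} elements consists of the labels of the paths from the initial to the final state. Our automata will be over direct powers such as $G^m$.

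\subsection{Equations and Diophantine sets}
A \emph{$G$-group} is a finitely generated group $L$ containing a specified copy of $G$. We write $\Hom(L)$ for the set of homomorphisms $L\to G$ that are the identity on $G$, and use a finite generating set $X$ of $L$ to regard it as a subset of $G^X$.

A subset of $G^m$ is \emph{closed} if it is the solution set of a system of equations with coefficients in $G$. Every system is equivalent to a finite subsystem \cite{Se7,RW}, and finite unions of closed sets are closed \cite{BMR}. So the closed sets form a Noetherian topology. A \emph{Diophantine} set is a coordinate projection of a closed set. Finite unions and intersections of Diophantine sets are Diophantine, as are their preimages under \emph{word maps}, that is, maps given by tuples of group words. For finite $\Omega\subseteq L\setminus\{1\}$, define the closed set
\[ Z(\Omega)=\{h\in\Hom(L): 1\in h(\Omega)\}. \]

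We call $L$ a \emph{limit group} if $Z(\Omega)\ne\Hom(L)$ for all such $\Omega$. Every non-empty irreducible closed subset of $\Hom(L)$ equals $\Hom(L')$ for a limit quotient $L'$ of $L$ \cite{BMR}. Limit groups are torsion-free and CSA (maximal abelian subgroups are malnormal), and their abelian subgroups are finitely generated \cite{Se7,KM3}.

\subsection{Parameters and relative length}
A \emph{marked group} is a $G$-group $L$ with a distinguished finite tuple of elements. We write $P$ for the subgroup generated by $G$ and this tuple, and assume that $X$ contains $\Sigma$ and the tuple. Note that $P$ is non-abelian. For a tuple $p$ in $G$, let $\Hom_p(L)$ be the set of $h\in\Hom(L)$ that send the distinguished tuple to $p$.

Let $\Sigma_p$ consist of $\Sigma$ together with the elements represented by subwords of the words $\slex(p_i)^{\pm1}$. We write $\widehat\Gamma_p$ and $|\cdot|_p$ for the Cayley graph and the word length over $\Sigma_p$. For $h\in\Hom_p(L)$ we put
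\[ \|h\|=\sum_{x\in X}|h(x)|_p. \]

\section{Background on hyperbolic groups and limit groups}\label{sec:background}

\subsection{Definable sets}
We use the following refinement of the quantifier elimination in \cite{Se7}.

\begin{proposition}[Kharlampovich and Myasnikov \cite{KM2}]\label{prop:qe}
Over $G$, every formula is equivalent to a Boolean combination of formulas
\[ \exists x\,\forall y\,\bigl(U(p,x)=1\ \wedge\ \neg(V(p,x,y)=1)\bigr), \]
where $p,x,y$ are tuples of variables and $U=1$, $V=1$ are finite systems of equations with coefficients in $G$.
\end{proposition}

\begin{proposition}[Sela \cite{Se8}]\label{prop:chain}
Let $D\subseteq G^m\times G^k$ be Diophantine, with fibres $D_q\subseteq G^m$ for $q\in G^k$. There is a bound, depending only on $D$, on the length of any strictly decreasing sequence $D_{q_1}\supsetneq D_{q_1}\cap D_{q_2}\supsetneq\cdots$.
\end{proposition}

This is stated for free groups as \cite[Theorem 2.1]{Se8}. Its extension to torsion-free hyperbolic groups is part of the proof of \cite[Theorem 5.2]{Se8}, and is recorded explicitly in the introduction to \cite{SeN}.

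\subsection{Surfaces and splittings}
A \emph{surface} will be compact and connected, with non-empty boundary and negative Euler characteristic. A measured lamination is \emph{arational} if it has positive intersection number with every essential non-peripheral closed curve. We call the pair of pants, the twice-holed projective plane and the once-holed Klein bottle \emph{small}. A small surface carries no arational lamination, and its mapping class group has a subgroup of finite index generated by commuting Dehn twists. Every other surface admits a pseudo-Anosov homeomorphism. See \cite{Sch,Ko,Pen}.

A \emph{surface splitting} of a $G$-group $L$ is an action on a simplicial tree with a distinguished orbit of pairwise non-adjacent vertices, such that:
\begin{itemize}
\item the stabiliser $Q$ of one of these vertices is identified with $\pi_1(S)$ for a surface $S$;
\item the edges at that vertex correspond bijectively, via their stabilisers, to the maximal boundary subgroups of $Q$;
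\item $G$ (or $P$, if $L$ is marked) fixes a vertex outside that orbit.
\end{itemize}
We may collapse all edges that do not meet the orbit. Then $L=\pi_1(S\cup K)$ for a complex $K$ with aspherical components, where $S\cap K=\partial S$ and the base point lies in $K$. Let $H(S)$ be the group of homeomorphisms of $S$ that fix $\partial S$ pointwise. Extending them by the identity on $K$, we get an action of $H(S)$ on $L$ that fixes $G$ (or $P$) pointwise.

\begin{proposition}[{Guirardel and Levitt \cite[Theorem 9.5]{GL}}]\label{prop:jsj}
Let $L$ be a marked limit group that is freely indecomposable relative to $P$. Then $L$ acts on a bipartite tree $T_J$, in which $P$ is elliptic, and which is invariant under all automorphisms that fix $P$. Vertex stabilisers in one class are maximal abelian. Those in the other class are non-abelian, and each is either \emph{rigid}, meaning elliptic in every splitting of $L$ over abelian groups relative to $P$, or the group $Q$ of a surface splitting given by $T_J$.
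\end{proposition}

For such an $L$, we define $\Mod(L)$ to be the group of automorphisms that fix $P$ pointwise and restrict to a conjugation on each rigid vertex group. It acts on each $\Hom_p(L)$ by precomposition.

\subsection{Actions on real trees}
We call an action on an $\R$-tree \emph{tame} if arc stabilisers are abelian, tripod stabilisers are trivial, and an arc with non-trivial stabiliser has the same stabiliser as each of its subarcs. Here arcs are non-degenerate and stabilisers are pointwise.

\begin{proposition}[{\cite[Theorem 5.1]{Gu}}]\label{prop:rips}
Let $L$ be a finitely generated torsion-free CSA group that is freely indecomposable relative to a finite family $\cK$ of subgroups. Let $T$ be an $\R$-tree with a minimal non-trivial tame action of $L$, in which the members of $\cK$ are elliptic. Then $T$ has an invariant family of subtrees, called \emph{pieces}, such that two pieces share at most one point and each arc is covered by finitely many pieces. Each piece $Y$ is
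\begin{itemize}
\item simplicial; or
\item a line on which $\Stab(Y)$ is abelian and has dense orbits; or
\item dual to an arational lamination on a compact (possibly closed) $2$-manifold with fundamental group $\Stab(Y)$.
\end{itemize}
\end{proposition}

The \emph{skeleton} is the simplicial tree whose vertices are the pieces and the points that lie in more than one piece, with adjacency given by inclusion. For a non-simplicial piece $Y$, let $T_Y$ be obtained from it by collapsing the edges that meet no translate of $Y$. Its edge stabilisers are abelian. The following is the non-simplicial part of the shortening argument; see \cite[Section 5]{RS1}, \cite{RW}, and \cite{Pe} for the relative setting.

\begin{proposition}\label{prop:shorten}
In this situation, let $Y$ be a non-simplicial piece, let $o\in T$ have non-abelian stabiliser, and let $X$ be a finite generating set of $L$. There is an automorphism $\alpha$ of $L$ with
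\[ \sum_{x\in X}d_T(o,\alpha(x)o)<\sum_{x\in X}d_T(o,xo), \]
which fixes $\Stab(o)$ pointwise and restricts to a conjugation on the stabiliser of each vertex of $T_Y$ other than the translates of $Y$.
\end{proposition}

\section{Test sets for Diophantine conditions}\label{sec:test}

Given an automaton, choose a path from $v$ to $v'$ for each ordered pair of states for which one exists. We take it to be as short as possible, so that it is empty when $v=v'$, and write $c(v,v')$ for its label. A \emph{step} is one of these paths, optionally followed by one more edge.

\begin{proposition}\label{prop:test}
Let $D\subseteq G^m\times G^k$ be Diophantine.
\begin{enumerate}
\item[(i)] Every $Y\subseteq G^m$ has a finite subset $Y_0$ such that, for all $q$, if $Y_0\subseteq D_q$ then $Y\subseteq D_q$.
\item[(ii)] There is a constant $N$ with the following property. Let $\cA$ be any automaton over $G^m$, and let $E$ be the set of labels of its accepting paths that consist of at most $N+1$ steps. For all $q$, if $E\subseteq D_q$ then $\Acc(\cA)\subseteq D_q$.
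\end{enumerate}
\end{proposition}

\begin{proof}
The sets $uD_qv$, with $u,v\in G^m$, are the fibres of a single Diophantine set. Call any intersection of them, including $G^m$, a \emph{flat}, and let $\spn(Y)$ be the smallest flat containing $Y$. By Proposition~\ref{prop:chain}, chains of flats have length at most some $N$. So there is a finite $Y_0\subseteq Y$ with $\spn(Y_0)$ maximal. Then $\spn(Y_0)=\spn(Y)$, which gives (i).

Define the \emph{height} of a flat to be the greatest length of a chain of flats below it. Translations permute the flats, so they preserve height and commute with $\spn$.

For (ii), take an accepting path with states $v_0,\ldots,v_n$, and write $\pi[a,b]$ for the label of its subpath from position $a$ to position $b$. We show that $\pi[0,n]\in\spn(E)$. Suppose that we have a position $a$, and a set $Y$ of labels of paths from $v_0$ to $v_a$ with $j$ steps each, such that $C=\spn(Y)$ contains $\pi[0,a]$ and has height at least $j$. To begin with, we can take $a=j=0$ and $Y=\{1\}$.

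If $C\pi[a,n]=Cc(v_a,v_n)$, then $\pi[0,n]\in\spn(Yc(v_a,v_n))\subseteq\spn(E)$, because $j\le N$. Otherwise, let $b>a$ be least such that $C\pi[a,b]\ne Cc(v_a,v_b)$. Then $C\pi[a,b]=Cc(v_a,v_{b-1})\pi[b-1,b]$. Put
\[ Y'=Yc(v_a,v_{b-1})\pi[b-1,b]\ \cup\ Yc(v_a,v_b). \]
Its elements label paths to $v_b$ with $j+1$ steps, and $\pi[0,b]\in\spn(Y')$. Also $\spn(Y')$ contains two distinct flats of the same height as $C$, so its height is greater. We can therefore continue with $b$, $j+1$ and $Y'$, and this can happen at most $N$ times.
\end{proof}

For fixed $D$, the set $E$ has polynomial size, and SLPs for its elements can be listed in polynomial time.

A \emph{word family} for a marked group $L$ is a set $\{e_t:t\in B\}$ of endomorphisms fixing $P$ pointwise, where $B$ is a finitely generated subgroup of some $L^r$, and $e_t(x)=w_x(X,t)$ for fixed words $w_x$, $x\in X$. The powers of a Dehn twist are an example.

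\begin{corollary}\label{cor:family}
For a word family $\{e_t\}$ and a Diophantine set $D\subseteq\Hom(L)$, the set $\{h\in\Hom(L): he_t\in D\text{ for all }t\}$ is Diophantine.
\end{corollary}

\begin{proof}
Let $D'_q=\{s\in G^r:(w_x(q,s))_{x\in X}\in D\}$. Given $h$, apply Proposition~\ref{prop:test}\,(ii) to $D'$, with $q=h(X)$, and to the one-state automaton whose loops are labelled by the images under $h$ of the generators of $B$ and their inverses. It shows that we need only check $he_t\in D$ for $t$ in the ball of radius $N+1$ in $B$. This finite set does not depend on $h$.
\end{proof}

\section{Constructing automata for free groups}\label{sec:free}

We begin with a form of recompression that respects inverses.

\begin{lemma}[\cite{Je,DJP}]\label{lem:parse}
Given an SLP for a freely reduced word $W$ of length at least $2$, we can compute in polynomial time SLPs for reduced words $W_0=W,W_1,\ldots,W_H$ in free groups $F_0,\ldots,F_H$, and inverse-closed sets $\Theta_i$ of two-letter words, with the following properties. Cut $W_i$ between consecutive letters $x,y$ whenever $xy\notin\Theta_i$, and call the resulting subwords \emph{blocks}.
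\begin{enumerate}
\item[(i)] Each block is a power of a letter or has length $2$.
\item[(ii)] $W_{i+1}$ is obtained from $W_i$ by regarding each block as one letter, with inverse blocks giving inverse letters.
\item[(iii)] $W_H$ is a single letter.
\end{enumerate}
\end{lemma}

\begin{proof}
For even $i$, let $\Theta_i$ consist of the words $xx$. For odd $i$, consecutive letters of $W_i$ are then neither equal nor inverse. Choose a set $\Lambda$ containing one letter from each inverse pair, and put $\Theta_i=\Lambda\Lambda^{-1}$. For random $\Lambda$, each pair of consecutive letters lies in $\Theta_i$ with probability $1/4$. The frequencies of pairs can be computed from the SLP, so the method of conditional expectations finds a $\Lambda$ that joins at least a quarter of them. Hence $H=O(\log|W|)$.

To compute $W_{i+1}$, process the variables of the SLP from the bottom up. Remove the first and last block from the value of each non-start variable, and insert them, with binary exponents, beside its occurrences. After this, every block is written explicitly in some right-hand side and can be replaced by a letter. The number of occurrences of variables never increases, and a round adds at most two letters for each occurrence. So all sizes remain polynomial.
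\end{proof}

Let $\sigma_i:F_{i+1}\to F_i$ send each letter to its block. For a proper prefix $Z$ of $W$, put $Z^{(0)}=Z$, and let $Z^{(i+1)}$ be the longest prefix of $W_{i+1}$ whose image under $\sigma_i$ is a prefix of $Z^{(i)}$. Then
\begin{equation}\label{eq:digits}
Z^{(H)}=1,\qquad Z^{(i)}=\sigma_i(Z^{(i+1)})\,y^{(i)},
\end{equation}
where $y^{(i)}$, the $i$-th \emph{digit} of $Z$, is a power of a letter.

\begin{proposition}\label{prop:prefix}
Fix a subset $J\subseteq\{1,\ldots,M\}$ and a system of equations of the form
\begin{equation}\label{eq:pair}
Z_a^{-1}Z_b=Z_c^{-1}Z_d
\end{equation}
in unknowns $Z_1,\ldots,Z_M$. Given $W$ as above and proper prefixes $\bar Z_j$ of $W$ for $j\in J$, we can construct in polynomial time an automaton over $F_0^M$ with the following properties. It accepts only solutions that satisfy $Z_j=\bar Z_j$ for $j\in J$, and it accepts every such solution that consists of proper prefixes of $W$.
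\end{proposition}

\begin{proof}
Let $C_i\subseteq F_i$ be the set of products of two subwords of $W_i^{\pm1}$, each of length at most $H$. An SLP of size $s$ has $O(sH^2)$ distinct subwords of length at most $H$, so $C_i$ can be listed in polynomial time.

A \emph{state of level $i$} assigns to each equation a pair $(u,v)\in C_i^2$, flagged as \emph{open} or \emph{closed}. There are polynomially many states. The initial state has level $H$, with all pairs open and equal to $(1,1)$. The final state has level $0$, with all pairs closed and equal to $(1,1)$.

Let $s'$ and $s$ be states of levels $i+1$ and $i$, and write $\sigma=\sigma_i$. Consider a tuple $(y_1,\ldots,y_M)$ of powers of letters of $F_i$, in which $y_j$ is the $i$-th digit of $\bar Z_j$ for $j\in J$. We say that it \emph{links} $s'$ to $s$ if, for each equation \eqref{eq:pair}, its pairs $(u',v')$ in $s'$ and $(u,v)$ in $s$ satisfy one of the following.
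\begin{enumerate}
\item[(a)] Both are open, $u=y_a^{-1}\sigma(u')y_b$ and $v=y_c^{-1}\sigma(v')y_d$.
\item[(b)] The first is open, the second is closed, and $y_a^{-1}\sigma(u')y_b=u\,y_c^{-1}\sigma(v')y_d\,v$.
\item[(c)] Both are closed, $u=y_a^{-1}\sigma(u')y_c$ and $v=y_d^{-1}\sigma(v')y_b$.
\end{enumerate}

We next describe all linking tuples. Fix letters $x_1,\ldots,x_M$, in one of polynomially many ways, and put $y_j=x_j^{e_j}$. Each condition says that a product of polynomially many powers of letters is trivial. The exponents are affine functions of $e\in\Z^M$, and boundedly many of them are non-constant. Merge adjacent powers of the same generator and delete powers whose exponent is identically zero, for as long as possible. If anything remains, the product can be trivial only if a non-constant exponent vanishes. Branch over which one does, record that linear equation, delete the power, and repeat. Each branching reduces the number of non-constant exponents. So the admissible $e$ form a union of boundedly many cosets of subgroups of $\Z^M$, which we find by integer linear algebra.

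The map $e\mapsto(\sigma_0\cdots\sigma_{i-1}(x_j^{e_j}))_j$ is a homomorphism $\Z^M\to F_0^M$. For each coset we add an auxiliary state, with an edge from $s'$ labelled by the image of a coset representative, loops labelled by the images of generators of the subgroup and their inverses, and an edge to $s$ labelled $1$. This completes the construction, which takes polynomial time.

An accepting path determines linking tuples at all levels. Use them as digits in \eqref{eq:digits} to define elements $Z_j^{(i)}\in F_i$, so that the label of the path is $(Z_j^{(0)})_j$. For an equation \eqref{eq:pair}, put
\[ U_i=(Z_a^{(i)})^{-1}Z_b^{(i)},\qquad V_i=(Z_c^{(i)})^{-1}Z_d^{(i)}. \]
By (a)--(c) and downward induction on $i$, an open pair $(u,v)$ at level $i$ satisfies $U_i=u$ and $V_i=v$, and a closed pair satisfies $U_i=uV_iv$. So $U_0=V_0$, and the label is a solution with the prescribed coordinates.

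Conversely, take such a solution consisting of proper prefixes. We find states that are linked by its digits, and can treat each equation separately. Let $\kappa_0$ be the reduced word for $U_0=V_0$. Whether there is a cut between two letters of a word $\kappa_i$ depends only on those letters. If $\kappa_i$ has at least one such internal cut, write
\[ \kappa_i=f_i\,\sigma_i(\kappa_{i+1})\,l_i, \]
where $f_i$ ends at the first internal cut and $l_i$ starts at the last. Let $r$ be the first index for which $\kappa_r$ has no internal cut. Then $r<H$, since $W_{H-1}$ is a single block.

We claim that, for $i\le r$, we have $U_i=\alpha_i\kappa_i\beta_i$ as words, with $|\alpha_i|,|\beta_i|\le i$, and that for $i<r$
\begin{equation}\label{eq:ends}
\sigma_i(\alpha_{i+1})=y_a^{(i)}\alpha_if_i,\qquad
\sigma_i(\beta_{i+1})\,y_b^{(i)}=l_i\beta_i
\end{equation}
in $F_i$. The claim is symmetric under inversion, so suppose that $Z_a$ is a prefix of $Z_b$. Given the factorisation of $U_i$, let $\alpha_{i+1}$ run from $Z_a^{(i+1)}$ to the first internal cut of $\kappa_i$, and let $\beta_{i+1}$ run from the last internal cut to $Z_b^{(i+1)}$. Then \eqref{eq:ends} holds. Each block of $\alpha_{i+1}$ ends at a letter of $\alpha_i$ or at the end of $f_i$, so $|\alpha_{i+1}|\le|\alpha_i|+1$. Similarly $|\beta_{i+1}|\le|\beta_i|+1$, which proves the claim. The same count of cuts gives $|U_i|\le 2r+1<2H$ for $i>r$.

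In the same way $V_i=\alpha_i'\kappa_i\beta_i'$ for $i\le r$, with the same $\kappa_i$, $f_i$, $l_i$ and $r$. At levels $i>r$ use the open pair $(U_i,V_i)$. At levels $i\le r$ use the closed pair $(\alpha_i\alpha_i'^{-1},\beta_i'^{-1}\beta_i)$. All of these lie in $C_i^2$. Conditions (a) and (b) follow from \eqref{eq:digits}, and (c) follows from \eqref{eq:ends}, because $f_i$ and $l_i$ cancel. So the solution is accepted.
\end{proof}

\begin{corollary}\label{cor:free}
Fix a finite system $\Psi(z,q)=1$ over $F$ and a constant $K$. There are word maps $w_1,\ldots,w_t$ such that, given a tuple $q$ of reduced words, we can construct in polynomial time automata $\cA_1,\ldots,\cA_t$ with the following property. The set $\bigcup_jw_j(\Acc(\cA_j))$ consists of solutions $z$, and contains every solution whose entries are products of at most $K$ letters and subwords of the $q_i^{\pm1}$.
\end{corollary}

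\begin{proof}
Let $W$ list the words $q_i$ and the letters of $\Sigma$, each followed by a new letter $\#$. Each $q_i$ and each letter has the form $\bar Z_a^{-1}\bar Z_b$ for known proper prefixes of $W$. In a solution of the stated kind, each entry is a product of at most $K$ words $Z_a^{-1}Z_b$ with $Z_a,Z_b$ proper prefixes.

Each equation now says that a product of boundedly many reduced words is trivial. These words can be subdivided into boundedly many parts that cancel in nested pairs. Introduce a further prefix for each subdivision point. Each cancelling pair gives an equation \eqref{eq:pair}, and these equations, with the known prefixes, formally imply $\Psi=1$. Only finitely many patterns arise, and in each of them $z$ is a fixed word map in the $Z_j$. Apply Proposition~\ref{prop:prefix} to each pattern, and then delete $\#$ from the labels.
\end{proof}

\section{Constructing automata for hyperbolic groups}\label{sec:hyp}

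We pass from $G$ to $F$ by means of canonical representatives.

\begin{proposition}\label{prop:canon}
For each $n$ there is a finite set of maps $\theta:G\to\Sigma^*$ with the following properties.
\begin{enumerate}
\item[(i)] The words $\theta(g)$ are uniformly quasigeodesic, $\theta(g)$ represents $g$, and $\theta(g^{-1})=\theta(g)^{-1}$.
\item[(ii)] Given $n$ triples $(g_1,g_2,g_3)$ with product $1$, there is a $\theta$ in the set such that, for each triple, we have factorisations of words
\[ \theta(g_a)=y_ac_ay_{a+1}^{-1}\qquad(a\in\Z/3), \]
where the $c_a$ have length bounded in terms of $n$, and $c_1c_2c_3$ is trivial in $G$.
\item[(iii)] An SLP for $\theta(g)$ is computable in polynomial time from an SLP for $g$.
\end{enumerate}
\end{proposition}

\begin{proof}
Parts (i) and (ii) are the theorem of Rips and Sela \cite{RS2}; see also \cite{Da,DG}. For (iii) we recall the form of their construction, in which the values of the constants do not matter.

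Each $\theta$ depends on an integer $l$. One considers local quasigeodesics from $1$ to $g$ that stay near a geodesic and are subdivided into local geodesics and short bridges, where all local geodesics except the first and last have length at least $l$. The \emph{cylinder} of $g$ consists of the vertices that lie on one of the local geodesics of such a path, at distance at least $l$ from its ends other than $1$ and $g$. For $v$ in the cylinder, consider the vertices of the cylinder that are more than a fixed distance from $v$. Let $N^-(v)$ consist of those that are nearer to $1$ than $v$ is, and $N^+(v)$ of those that are further. Put
\begin{align*}
\mathrm{Diff}(u,v)={}&|N^-(u)\setminus N^-(v)|-|N^-(v)\setminus N^-(u)|\\
&+|N^+(v)\setminus N^+(u)|-|N^+(u)\setminus N^+(v)|.
\end{align*}
The \emph{slices} are the classes of the relation $\mathrm{Diff}=0$, ordered by the sign of $\mathrm{Diff}$. They have bounded diameter, and consecutive slices are a bounded distance apart. The word $\theta(g)$ is read along a path that follows the slices in order. Each of its short segments depends only on the slices concerned, up to translation.

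Let $w=\slex(g)$. We check that all of this is definable in monadic second-order logic over $w$. A vertex in a fixed neighbourhood of the path $w$ is specified by a position in $w$ and an element of a fixed ball. Equality and labelled adjacency of such vertices are determined by bounded subwords of $w$. A uniform quasigeodesic visits each vertex boundedly often, so it can be encoded, with its subdivision, by finitely many sets of positions. The conditions on it are local, apart from a reference to geodesics, and geodesic words form a regular language. So the cylinder is definable.

For a vertex $v$ near position $i$, the bounded integer $|v|-i$ is definable, since geodesics to $v$ fellow travel synchronously with $w$. So $N^\pm$ are definable. When $u$ and $v$ are a bounded distance apart, the four sets in the formula for $\mathrm{Diff}(u,v)$ lie in a bounded neighbourhood of $u$. Hence the slices, their successor relation, and the path $\theta(g)$ are definable.

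For $g\ne1$, divide this path at its first visits to the spheres of radii $1,\ldots,|w|-1$. This writes $\theta(g)=\omega_1\cdots\omega_{|w|}$, where the $\omega_i$ have bounded length and are definable from $w$ and $i$. By B\"uchi's theorem, a finite automaton accepts precisely the shortlex words $w$ with their $i$-th letters annotated by $\omega_i$.

Now take an SLP for $w$. For each variable $A$, and each pair of states joined by a run over some annotation of the value of $A$, create a variable that derives the annotation of one such run. These variables can be defined from the bottom up, and one of them derives $\theta(g)$.
\end{proof}

\begin{theorem}\label{thm:automata}
Fix a marked group $L$ and a constant $K$. There are word maps $w_1,\ldots,w_t$ such that, given $p$, we can construct in polynomial time automata $\cA_j$ over direct powers of $G$ for which the set $R_p=\bigcup_jw_j(\Acc(\cA_j))$ satisfies
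\[ \{h\in\Hom_p(L):\|h\|\le K\}\subseteq R_p\subseteq\Hom_p(L). \]
\end{theorem}

\begin{proof}
In this proof, bounds depend only on $L$ and $K$. Adjoin $1$ and the elements of $\Sigma$ to $p$, so that $\Hom_p(L)$ is defined by a fixed finite system with coefficients $p$. Let $h\in\Hom_p(L)$ with $\|h\|\le K$. Each $h(x)$ is a product of at most $2K$ elements $u^{\pm1}$, where $u$ is a prefix of some $\slex(p_i)$.

For each such $u$, form the triple $(u,u^{-1}p_i,p_i^{-1})$. Form further triples that build up the $h(x)$, and then the left-hand sides of the equations, one multiplication at a time. We obtain a solution of one of finitely many triangular systems with coefficients $p$. Every solution of such a system gives an element of $\Hom_p(L)$.

Choose $\theta$, and words $y_a$ and $c_a$ for each triple, as in Proposition~\ref{prop:canon}. Let $q_i$ be the free reduction of $\theta(p_i)$. Regard the identities $\theta(g_a)=y_ac_ay_{a+1}^{-1}$ as a system $\Psi$ over $F$, with coefficients $q_i$ and $c_a$, and with the remaining $\theta(g_a)$ and the $y_a$ as unknowns. There are finitely many possibilities for $\theta$ and $\Psi$. Every solution of $\Psi$ projects to a solution of the triangular system.

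Call a word \emph{simple} if each of its prefixes is equal in $F$ to a product of boundedly many letters and subwords of the $q_i^{\pm1}$. A freely trivial subword of the quasigeodesic $\theta(p_i)$ has bounded length, so $\theta(p_i)$ is simple.

In a triple $(u,u^{-1}p_i,p_i^{-1})$, the word $y_2$ labels a path that is common to quasigeodesics from $1$ to $u$ and from $u$ to $p_i$. Since $u$ lies on a geodesic from $1$ to $p_i$, this path stays near $u$, and so has bounded length. The words $y_1^{\pm1}$ and $y_3^{\pm1}$ are subwords of $\theta(p_i)^{\pm1}$. Hence all three sides are simple. In any triple, if two sides are simple then so is the third. By induction, all of the words $\theta(g_a)$ and $y_a$ are simple.

So it suffices to compute $q$ for each $\theta$, apply Corollary~\ref{cor:free} to each $\Psi$, and project the labels to $G$.
\end{proof}

\section{The geometry of the graphs $\widehat\Gamma_p$}\label{sec:geom}

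We fix a non-principal ultrafilter on $\mathbb{N}$. Limits, asymptotic notation and the phrase `almost all' refer to it.

\subsection{Limiting actions}

\begin{lemma}\label{lem:limit}
Let $L$ be a $G$-group, $h_n\in\Hom(L)$, $p_n$ tuples in $G$, and $\lambda_n\to\infty$. Suppose that each $g\ne1$ in $L$ satisfies $|h_n(g)|_{p_n}=O(\lambda_n)$, and $h_n(g)\ne1$ for almost all $n$. Let $\rho_n$ be the metric of $\widehat\Gamma_{p_n}$, and let $(T,o)$ be the ultralimit of $(\widehat\Gamma_{p_n},\rho_n/\lambda_n,1)$.
\begin{enumerate}
\item[(i)] $T$ is an $\R$-tree, and the action of $L$ on it is tame.
\item[(ii)] If $c\ne1$ fixes points $(u_n)$ and $(v_n)$ of $T$, then there are integers $m_n$ with $\rho_n(u_n,h_n(c)^{m_n}v_n)=o(\lambda_n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A geodesic of $\Gamma$ that joins adjacent vertices of $\widehat\Gamma_p$ fellow travels with a path whose vertices are pairwise adjacent in $\widehat\Gamma_p$. So it has bounded diameter there. By \cite[Corollary 2.4]{KR}, it follows that $\widehat\Gamma_p$ is hyperbolic, and that each geodesic of $\Gamma$ is at bounded Hausdorff distance in $\widehat\Gamma_p$ from a geodesic with the same endpoints. The constants do not depend on $p$. Thus $T$ is an $\R$-tree, and
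\begin{equation}\label{eq:diam}
\text{a $\Gamma$-geodesic from $x$ to $y$ has $\rho_n$-diameter at most $\rho_n(x,y)+O(1)$.}
\end{equation}

For $g\ne1$ in $G$, let $\ell(g)$ be its stable length. Let $A(g)$ be a geodesic line in $\Gamma$ joining its fixed points at infinity, chosen to depend only on the maximal cyclic subgroup containing $g$. We use the following standard facts, whose constants depend only on $G$.
\begin{itemize}
\item $\ell(g)$ is bounded away from $0$, and $g^m$ translates $A(g)$ by $m\ell(g)$, up to bounded error.
\item A geodesic from $x$ to $gx$ passes near $x'$ and $gx'$, where $x'$ is a nearest point to $x$ on $A(g)$.
\item If $A(g)$ and $A(g')$ fellow travel for a sufficiently large multiple of $\ell(g)+\ell(g')$, then $g$ and $g'$ commute.
\end{itemize}

For $g\ne1$ in $L$, write $g_n=h_n(g)$. Let $A_\infty(g)\subseteq T$ be the set of limits of points of the $A(g_n)$, and let $t_n(g)$ be the supremum of the $\rho_n$-diameters of the segments of $A(g_n)$ of $\Gamma$-length $\ell(g_n)$. By \eqref{eq:diam} and the first two facts, $g$ fixes $x\in T$ if and only if $x\in A_\infty(g)$ and $t_n(g)=o(\lambda_n)$. So the fixed set of $g$ is empty or equal to $A_\infty(g)$. Of any three points of $A_\infty(g)$, one lies between the other two. Hence tripod stabilisers are trivial. Also (ii) follows, since a power of $c_n$ moves any point of $A(c_n)$ to within $\rho_n$-distance $t_n(c)+O(1)$ of any other.

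Suppose that $g,g'\ne1$ both fix distinct points $u$ and $v$. Represent these by $u_n,v_n\in A(g_n)$, and also by $u_n',v_n'\in A(g_n')$. Consider the geodesic quadrilateral in $\Gamma$ with these vertices. By \eqref{eq:diam}, its sides $[u_n,u_n']$ and $[v_n,v_n']$ have $\rho_n$-diameter $o(\lambda_n)$. So its other two sides fellow travel in $\Gamma$ along segments whose $\rho_n$-diameter is comparable to $\lambda_n$. Since $t_n(g)$ and $t_n(g')$ are $o(\lambda_n)$, the ratio of the $\Gamma$-length of these segments to $\ell(g_n)+\ell(g_n')$ tends to infinity. Hence $g$ and $g'$ commute. Then $A_\infty(g)=A_\infty(g')$, so they have the same fixed set. This gives the two remaining conditions for tameness.
\end{proof}

\subsection{Short solutions}

\begin{proposition}\label{prop:short}
Let $L$ be a marked limit group that is freely indecomposable relative to $P$. There are a constant $K$ and a finite set $\Omega\subseteq L\setminus\{1\}$ such that, for each $h\in\Hom(L)$, some $\alpha\in\Mod(L)$ satisfies $\|h\alpha\|\le K$ or $h\alpha\in Z(\Omega)$.
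\end{proposition}

\begin{proof}
Otherwise there are $h_n\in\Hom_{p_n}(L)$ such that $h_n$ minimises $\|\cdot\|$ in its $\Mod(L)$-orbit, $\lambda_n=\|h_n\|>n$, and $h_n$ kills none of the first $n$ non-trivial elements of $L$. Apply Lemma~\ref{lem:limit}. Then $\sum_xd_T(o,xo)=1$, and $P$ fixes $o$. As $P$ is non-abelian, it fixes no other point. So the action is non-trivial and its minimal subtree contains $o$. Replace $T$ by that subtree, and apply Proposition~\ref{prop:rips} with $\cK=\{P\}$.

Suppose that a piece $Y$ is not simplicial. Each rigid vertex group $R$ of $T_J$ is elliptic in $T_Y$. It is not conjugate into $\Stab(Y)$. This is clear if $\Stab(Y)$ is abelian. In the other case, $R$ would be elliptic in the splittings along all curves, and so would be a cyclic peripheral subgroup. So the automorphism $\alpha$ of Proposition~\ref{prop:shorten} lies in $\Mod(L)$. But $\lim\|h_n\alpha\|/\lambda_n<1$, a contradiction.

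Hence $T$ is simplicial. After subdividing, we may assume that $o$ is a vertex and that there are no inversions. Let $e=[u,v]$ be an edge. It is fixed by some $c\ne1$, by free indecomposability. For $x\in X$, suppose that $[o,xo]$ crosses in order the translates $g_1e,\ldots,g_re$ of $e$. Put $c_i=g_ic^{\pm1}g_i^{-1}$, with positive sign when the crossing is from $g_iu$ to $g_iv$. The Dehn twist by $c^m$ along $e$ is given by
\[ \alpha_m(x)=c_1^m\cdots c_r^m\,x. \]
It fixes $P$ and acts by conjugation on each vertex stabiliser of $T$. Since rigid groups are elliptic in $T$, it lies in $\Mod(L)$.

Take $m_n$ from Lemma~\ref{lem:limit}\,(ii). Then $h_n(c_i)^{m_n}$ moves the exit point of the $i$-th crossing to within $o(\lambda_n)$ of its entry point. By the triangle inequality,
\[ \lim\,|h_n\alpha_{m_n}(x)|_{p_n}/\lambda_n\le d_T(o,xo)-r\,d_T(u,v). \]
By minimality of $T$, we have $r>0$ for some $x$. So again $h_n$ is not shortest in its orbit.
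\end{proof}

\begin{corollary}\label{cor:short}
For each marked group $L$ there is a constant $K$ such that every non-empty $\Hom_p(L)$ contains some $h$ with $\|h\|\le K$.
\end{corollary}

\begin{proof}
We use Noetherian induction on the closed set $\Hom(L)$. By passing to irreducible components, we may assume that $L$ is a limit group. If $L=L_0*L_1$ with $P\le L_0$ and $L_1\ne1$, then we can change any solution so that it kills $L_1$, and it then lies in a fixed proper closed subset. Otherwise apply Proposition~\ref{prop:short}, noting that $Z(\Omega)$ is a proper closed subset.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eq}]
We may assume that $U=1$ has a solution for some $p$. Then $L=\langle G,x,p\mid U\rangle$ is a marked group. Apply Theorem~\ref{thm:automata} with the constant of Corollary~\ref{cor:short}. A solution exists if and only if some $\cA_j$ has an accepting path, and a shortest such path provides one.
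\end{proof}

In particular, compressed membership in any fixed Diophantine set is decidable in polynomial time.

\section{Making Diophantine conditions invariant}\label{sec:inv}

Shortening a homomorphism may move it into or out of a given Diophantine set $D$. We therefore need a Diophantine condition on $h$ that controls its whole orbit. The main work concerns surfaces.

We call a simple closed curve \emph{admissible} if it is two-sided, is not boundary parallel, and bounds neither a disc nor a M\"obius band. A \emph{multicurve} is a positively weighted family of disjoint, pairwise non-isotopic admissible curves.

\begin{lemma}\label{lem:lam}
A surface $S$ that is not small carries an arational measured lamination $\xi$ that is a limit of multicurves, and is not the pull-back of an arational lamination under any covering $S\to S'$ of degree greater than $1$.
\end{lemma}

\begin{proof}
Let $\mu$ be a maximal multicurve with pairwise distinct weights. Its complementary components have Euler characteristic $-1$.

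Suppose that $\mu=f^*\mu'$ for a covering $f:S\to S'$ of degree greater than $1$. As the weights are distinct, each curve of $\mu$ is the full preimage of a curve of $\mu'$. By Euler characteristic, each complementary component maps with degree $1$. A two-sided curve of $\mu'$ would thus be covered with degree $1$, which is impossible. So all curves of $\mu'$ are one-sided, and their complement is connected. Hence $S'$ is non-orientable with $\chi(S')=-1$. So $S'$ is small, and carries no arational lamination.

Let $\Lambda$ be the closure of the mapping class group orbit of $\mu$ in the space of projective measured laminations. There are countably many proper coverings $S\to S'$ with $S'$ not small. For each of them, the set of pull-backs is compact and, by the above, misses the orbit of $\mu$. So it is nowhere dense in $\Lambda$.

The attracting lamination of a pseudo-Anosov homeomorphism lies in $\Lambda$. Its images under suitable products of powers of the twists along the curves of $\mu$ converge to $\mu$. So arational laminations are dense in $\Lambda$. Hence, for each essential non-peripheral curve $a$, the closed set defined by $i(a,\cdot)=0$ is nowhere dense in $\Lambda$. Baire's theorem now provides $\xi$.
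\end{proof}

\begin{proposition}\label{prop:surface}
Let $L$ be a marked group with a surface splitting, with vertex group $Q=\pi_1(S)$, and let $D\subseteq\Hom(L)$ be Diophantine. There are a Diophantine set $D'\subseteq\Hom(L)$ and a finite set $\Omega\subseteq Q\setminus\{1\}$ such that:
\begin{enumerate}
\item[(i)] if $hH(S)\subseteq D$, then $h\in D'$;
\item[(ii)] if $h\in D'$, then $hH(S)\subseteq D\cup Z(\Omega)$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $S$ is small, then $\{h:hH(S)\subseteq D\}$ is itself Diophantine. To see this, intersect over finitely many coset representatives, and apply Corollary~\ref{cor:family} to each of finitely many commuting twists. So assume that $S$ is not small.

We claim that there are an $H(S)$-invariant Diophantine set $E\subseteq D$ and a finite $\Omega\subseteq Q\setminus\{1\}$ such that every $h$ with $hH(S)\subseteq D$ lies in $E\cup Z(\Omega)$. The proposition follows, with $D'$ the union of $E$ and the closed set $\{h:hH(S)\subseteq Z(\Omega)\}$.

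Suppose that the claim is false. List the invariant Diophantine subsets of $D$ as $E_1,E_2,\ldots$. Choose $h_n\notin E_1\cup\cdots\cup E_n$ such that $h_nH(S)\subseteq D$, and $h_n$ kills none of the first $n$ non-trivial elements of $Q$.

\smallskip\noindent\textbf{Step 1: a test sequence.}
Write $L=\pi_1(S\cup K)$, and add a base point on each component of $\partial S$. By choosing paths to these points, extend $h_n$ to a multiplicative map from homotopy classes of paths between base points to $G$. For $\tau\in H(S)$, the maps $h_n\tau$ and $h_n$ agree on paths in $K$.

Let $\mu=\sum w_j\gamma_j$ be a multicurve, and let $a$ be a path in $S$ between base points. Let $\tau$ be the product of the $m_j$-th powers of the twists along the $\gamma_j$. Then $\tau(a)$ is obtained from $a$ by multiplying by a conjugate of $\gamma_j^{\pm m_j}$ for each essential crossing with $\gamma_j$. Consecutive conjugates do not commute, and for large $n$ neither do their images under $h_n$. So, for fixed large $n$ and $m_j=\lfloor tw_j/\ell(h_n(\gamma_j))\rfloor$, we have
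\[ |h_n\tau(a)|/t\to i(a,\mu)\quad\text{as }t\to\infty. \]

Take $\xi$ from Lemma~\ref{lem:lam}. A diagonal argument gives $\tau_n\in H(S)$ and $\lambda_n\to\infty$ such that $|h_n\tau_n(a)|/\lambda_n$ tends to $i(a,\xi)$ for each path $a$ in $S$, and to $0$ for each path in $K$.

So $L$ acts, through the $h_n\tau_n$, on the ultralimit $T$ of the graphs $\Gamma$ rescaled by $\lambda_n$. The lifts of the base points to the universal cover of $S\cup K$ map equivariantly to $T$. Those in one lift of a component of $K$ all have the same image. Those on the lift of $S$ stabilised by $Q$ span a copy of the tree $T_\xi$ dual to $\xi$, and their images are its points with non-trivial stabiliser in $Q$. We call these its \emph{boundary points}.

\smallskip\noindent\textbf{Step 2: extending the sequence.}
Write $D$ as the image of $\Hom(N)$, for a homomorphism of $G$-groups $L\to N$. Mark $N$ by the image of $X$. By Corollary~\ref{cor:short}, $h_n\tau_n$ extends to some $g_n\in\Hom(N)$ whose values on generators have length $O(\lambda_n)$.

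Let $N_\infty$ be the quotient of $N$ by the subgroup of elements killed by almost all $g_n$. It embeds in an ultrapower of $G$, so it is torsion-free and CSA. By the Noetherian property, almost all $g_n$ factor through it. Let $N'$ be the smallest free factor of $N_\infty$ that contains the image of $L$, and let $\iota:L\to N'$ be the natural map. By Lemma~\ref{lem:limit}, with the $p_n$ empty, $N'$ has a tame action on $T$, which extends that of $L$. Since $Q$ acts faithfully on $T_\xi$, we may identify $Q$ with $\iota(Q)$.

Let $\cK$ consist of the images of the fundamental groups of the components of $K$. They are elliptic in $T$. Consider a free splitting of $N'$ relative to $\cK$. The group $Q$ is elliptic in it, because $Q$ does not split freely relative to its boundary subgroups. Adjacent vertex groups of $L$ have images that meet non-trivially, so they fix the same vertex. Hence $\iota(L)$ is elliptic, and the splitting is trivial. So Proposition~\ref{prop:rips} applies to the minimal subtree of $N'$.

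\smallskip\noindent\textbf{Step 3: the surface survives in $N'$.}
The tree $T_\xi$ is indecomposable, and so lies in a single piece $Y$ \cite[Section 1]{Gu}. As $T_\xi$ has dense orbits and is not a line, $Y$ is dual to an arational lamination on some $S'$. The inclusion $Q\le\pi_1(S')$ takes boundary subgroups into point stabilisers, and hence into boundary subgroups. It is therefore induced by a finite covering $S\to S'$, under which the lamination pulls back to $\xi$. By the choice of $\xi$, the degree is $1$. Thus $Y=T_\xi$ and $\Stab(Y)=Q$.

A point at which $Y$ meets another piece is a boundary point, since otherwise the skeleton would give a free splitting relative to $\cK$. Add the remaining boundary points of translates of $Y$ to the skeleton. This gives a surface splitting $N'=\pi_1(S\cup K')$. By Step~1, the tree of the splitting of $L$ maps equivariantly to this tree, and the map is an isomorphism on the star of each surface vertex. Hence $\iota$ is induced by a map $S\cup K\to S\cup K'$ that is the identity on $S$ and takes $K$ into $K'$. It follows that $\iota$ commutes with the two actions of $H(S)$.

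So the Diophantine set $E=\{g\iota:g\in\Hom(N')\}$ is $H(S)$-invariant. It is contained in $D$, because $N_\infty$ retracts onto $N'$. For almost all $n$ it contains $h_n\tau_n$, and hence $h_n$. But $E$ is one of the $E_j$, which contradicts the choice of the $h_n$.
\end{proof}

\begin{theorem}\label{thm:invariant}
Let $L$ be a marked limit group that is freely indecomposable relative to $P$, and let $D\subseteq\Hom(L)$ be Diophantine. There are a Diophantine set $D_*\subseteq\Hom(L)$ and a finite set $\Omega_*\subseteq L\setminus\{1\}$ such that:
\begin{enumerate}
\item[(i)] for each $p$, if $\Hom_p(L)\subseteq D$ then $\Hom_p(L)\subseteq D_*$;
\item[(ii)] if $h\in D_*$, then $h\,\Mod(L)\subseteq D\cup Z(\Omega_*)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The group $\Mod(L)$ preserves $T_J$, and each edge group of $T_J$ is cyclic or lies in a rigid group. So a subgroup $M_0$ of finite index acts trivially on the quotient graph, and by conjugation on each edge group. Let $S_1,\ldots,S_s$ be the surfaces of $T_J$, and let $\alpha\in M_0$.

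The outer automorphism that $\alpha$ induces on $\pi_1(S_i)$ preserves the boundary classes, so it comes from $H(S_i)$. On an abelian vertex group $A$, the induced automorphism fixes the incident edge groups pointwise, by the CSA property. So it fixes pointwise the smallest direct factor $A_0$ that contains them. Write $A=A_0\oplus\Z^r$. The endomorphisms of $A$ that fix $A_0$ are indexed by $A^r$. They extend to $L$, by the identity on the other vertex groups and the stable letters, and form a word family.

An element of $M_0$ that acts by conjugation on every vertex group is a product of commuting twists, one for each edge of the quotient graph, by elements of the adjacent abelian vertex groups \cite[Section 2]{Le}. The twists along one edge also form a word family. Thus there are word families $\mathcal{E}_1,\ldots,\mathcal{E}_t$ such that each $\alpha\in M_0$ has the form
\[ \alpha=e_t\cdots e_1\,\tau_s\cdots\tau_1,\qquad e_j\in\mathcal{E}_j,\quad\tau_i\in H(S_i). \]

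Write $\Mod(L)=\bigcup_lM_0\beta_l$ as a finite union, and put $D_0=\{h:h\beta_l\in D\text{ for all }l\}$. For $i=1,\ldots,s$, obtain $D_i$ and $\Omega_i$ by applying Proposition~\ref{prop:surface} to $S_i$ and $D_{i-1}$. For $j=1,\ldots,t$, put $D_{s+j}=\{h:h\mathcal{E}_j\subseteq D_{s+j-1}\}$, which is Diophantine by Corollary~\ref{cor:family}. Let $D_*=D_{s+t}$. All of the endomorphisms used fix $P$, so (i) follows by induction.

Let $h\in D_*$, and let $\alpha$ be as above. Then $he_t\cdots e_1\in D_s$. As we apply $\tau_s,\ldots,\tau_1$ in turn, each $\tau_i$ takes us from $D_i$ into $D_{i-1}$ or into $Z(\Omega_i)$. In the second case we remain in $Z(\Omega_i)$, since the other $\tau_j$ act on $\pi_1(S_i)$ by conjugation. So $h\alpha\in D_0\cup Z(\bigcup_i\Omega_i)$, and (ii) holds with $\Omega_*=\bigcup_{i,l}\beta_l^{-1}(\Omega_i)$.
\end{proof}

\section{Completing the proof}\label{sec:final}

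Theorem~\ref{thm:main} will follow from Proposition~\ref{prop:qe} and the next result.

\begin{theorem}\label{thm:incl}
Fix a marked group $L$ and a Diophantine set $D\subseteq\Hom(L)$. Given SLPs for $p$, we can decide in polynomial time whether $\Hom_p(L)\subseteq D$.
\end{theorem}

\begin{proof}
We use Noetherian induction on $\Hom(L)$, proving the statement for all $D$ at once. So we may assume that, for each fixed proper closed subset $Z$ of $\Hom(L)$ and each fixed Diophantine set $D'$, the condition $Z\cap\Hom_p(L)\subseteq D'$ is decidable in polynomial time. This settles the case in which $\Hom(L)$ is reducible, and the empty case is trivial. So we may assume that $L$ is a limit group.

\smallskip\noindent\textbf{Case 1.} $L=L_0*L_1$, with $P\le L_0$ and $L_1\ne1$.

Then $\Hom(L)=\Hom(L_0)\times Y$, where $Y$ is the set of all homomorphisms from $L_1$ to $G$. By Proposition~\ref{prop:test}\,(i), in the definition of
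\[ D_0=\{h\in\Hom(L_0):(h,y)\in D\text{ for all }y\in Y\} \]
we can replace $Y$ by a finite subset. So $D_0$ is Diophantine. We have $\Hom_p(L)\subseteq D$ if and only if $\Hom_p(L_0)\subseteq D_0$. The inductive hypothesis applies, since $L_0$ is a proper quotient of $L$.

\smallskip\noindent\textbf{Case 2.} $L$ is freely indecomposable relative to $P$.

Take $K$ and $\Omega$ from Proposition~\ref{prop:short}, $D_*$ and $\Omega_*$ from Theorem~\ref{thm:invariant}, and $R_p$ from Theorem~\ref{thm:automata}. We claim that $\Hom_p(L)\subseteq D$ if and only if all of the following hold:
\begin{enumerate}
\item[(a)] $Z(\Omega_*)\cap\Hom_p(L)\subseteq D$;
\item[(b)] $Z(\Omega)\cap\Hom_p(L)\subseteq D_*$;
\item[(c)] $R_p\subseteq D_*$.
\end{enumerate}
They are necessary by Theorem~\ref{thm:invariant}\,(i). Conversely, suppose that they hold, and let $h\in\Hom_p(L)$. By Proposition~\ref{prop:short}, some $h\alpha$ with $\alpha\in\Mod(L)$ lies in $R_p$ or in $Z(\Omega)$. By (b) and (c), it lies in $D_*$. Theorem~\ref{thm:invariant}\,(ii) gives $h\in D\cup Z(\Omega_*)$, and so $h\in D$ by (a).

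Conditions (a) and (b) are decidable in polynomial time by induction. Condition (c) says that $\Acc(\cA_j)\subseteq w_j^{-1}(D_*)$ for each $j$, and each $w_j^{-1}(D_*)$ is a fixed Diophantine set. By Proposition~\ref{prop:test}\,(ii), it suffices to test polynomially many tuples, given by SLPs of polynomial size, for membership in these sets. Theorem~\ref{thm:eq} does this in polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It is enough to treat one formula of the form in Proposition~\ref{prop:qe}. We may assume that $U=1$ has a solution for some $p$. Let $L=\langle G,p,x\mid U\rangle$, marked by $p$, and let $D\subseteq\Hom(L)$ be defined by $\exists y\,V(p,x,y)=1$. The formula holds of $p$ precisely when $\Hom_p(L)\not\subseteq D$, and Theorem~\ref{thm:incl} decides this in polynomial time.
\end{proof}

\end{document}
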